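\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\R}{\mathbb{R}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\fin}{f^{\rm in}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\bb}{\mathfrak{b}}
\newenvironment{pf}[1][Proof]{\noindent\textit{#1: }}{\hspace*{\fill}$\Box$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Global existence and final state of galactic dynamics\\ in general relativity and in relativistic scalar gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study self-gravitating collisionless matter for large times, assuming neither dispersion nor closeness to equilibrium. For the spherically symmetric Einstein-Vlasov system we prove global existence and causal geodesic completeness whenever the square of the ADM mass, times a weighted supremum of the initial distribution, lies below a universal constant. This covers every spherical Newtonian datum, bound or not, once the speed of light is large. We also show that every global solution splits into a central object and stars which escape with a limiting velocity. For the Nordstr\"om-Vlasov system, with no restriction on symmetry or size, we prove that the energy distribution converges in the variable $x/t$. The limit consists of galaxies in uniform motion, free stars, and energy moving at the speed of light. Its binding energy decides whether the solution disperses.
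\end{abstract}

\section{Introduction}

A basic question of stellar dynamics is what becomes of an isolated galaxy which is not in equilibrium. If collisions are neglected, the stars are described by a function $f\geq0$ on phase space which solves a Vlasov equation coupled to a theory of gravity. We consider two relativistic theories, in normalized units and with stars of unit mass.

The first theory is general relativity. In spherical symmetry, with the metric written as $-e^{2\mu}dt^2+e^{2\lambda}dr^2+r^2d\Omega^2$, the Einstein-Vlasov system for $f(t,x,v)$ reads
\begin{gather}
\partial_tf+e^{\mu-\lambda}\frac{v}{\jv}\cdot\nabla_xf-\big(\lambda_tw+e^{\mu-\lambda}\mu_r\jv\big)\frac xr\cdot\nabla_vf=0,\label{ev1}\\
e^{-2\lambda}=1-\frac{2m}r,\qquad \mu_r=e^{2\lambda}\Big(\frac m{r^2}+4\pi r\varpi\Big),\qquad \mu(t,\infty)=0.\label{ev2}
\end{gather}
Here $x,v\in\R^3$, $r=|x|$, $w=x\cdot v/r$, $\jv=\sqrt{1+|v|^2}$, and
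\[
m=\int_{|x|\leq r}\rho\,dx,\quad\rho=\int\jv f\,dv,\quad j=\int wf\,dv,\quad\varpi=\int\frac{w^2}{\jv}f\,dv.
\]
Solutions also satisfy $\lambda_t=-4\pi re^{\lambda+\mu}j$. They conserve the energy (ADM mass) $H=\int\rho\,dx$ and the rest mass $M=\iint e^\lambda f\,dv\,dx$.

Global existence is known for small data \cite{RR1}, even without symmetry \cite{FJS,LT}, and for outgoing matter \cite{AKR1}. All these solutions disperse, and the proofs rely on it. Data with a Newtonian limit were shown in \cite{RR2} to launch solutions on any fixed time interval when the speed of light is large. A first singularity can only occur at the center \cite{RRS,DR}, and black holes do form from suitable data \cite{AKR2}. For matter that does not disperse, see the linear stability theory in \cite{HLR,Re} and the study \cite{Eo} of small amounts of matter orbiting a black hole. As stressed in \cite{Re}, the ADM mass gives only an $L^1$ bound on $\rho$, so it does not prevent collapse. Our first goal is a criterion that excludes collapse for all time without forcing dispersion. Its model is the theorem of Glassey and Schaeffer \cite{GS} for the relativistic Vlasov-Poisson system.

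The second theory is scalar gravity, where no symmetry will be needed. In the variables used by Calogero, S\'anchez and Soler \cite{CSS}, the Nordstr\"om-Vlasov system for $f(t,x,p)$ and $\phi(t,x)$ is
\begin{gather}
\partial_tf+\hat p\cdot\nabla_xf-\nabla_xE\cdot\nabla_pf=0,\qquad E=\sqrt{e^{2\phi}+|p|^2},\quad\hat p=p/E,\label{nv1}\\
\Box\phi:=\phi_{tt}-\Delta\phi=-S,\qquad S=e^{2\phi}\int f\,\frac{dp}E.\label{nv2}
\end{gather}
For this system we put $n=\int f\,dp$, $J=\int\hat pf\,dp$, $\LL=\frac12(\phi_t^2-|\nabla\phi|^2)$ and
\begin{gather*}
\rho=\int Ef\,dp+\tfrac12\phi_t^2+\tfrac12|\nabla\phi|^2,\qquad q=\int pf\,dp-\phi_t\nabla\phi,\\
\tau=\int p\otimes p\,f\,\frac{dp}E+\nabla\phi\otimes\nabla\phi+\LL\,I.
\end{gather*}
The local conservation laws are
\begin{equation}\label{cons}
\partial_tn+\nabla\cdot J=0,\qquad\partial_t\rho+\nabla\cdot q=0,\qquad\partial_tq+\nabla\cdot\tau=0.
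\end{equation}
Thus $M=\int n$, $H=\int\rho$ and $Q=\int q$ are constant, and so is $\|f\|_\infty$.

Classical solutions are global \cite{C}, and small ones disperse \cite{Fr,Wa}; see \cite{B} for related models. In \cite{CSS} it is shown that $\int|x|^2\rho\,dx$ grows quadratically if $H>M$, and that certain steady states with $H<M$ are orbitally stable. Newtonian moment inequalities of the same kind are in \cite{DSS,CCSS}. Such inequalities do not say how the energy is shared between what stays and what leaves. Our second goal is to answer this for arbitrary data, in the spirit of the final evolution theorems for the $N$-body problem \cite{MS,De}.

Each part rests on one observation. In general relativity a star feels, besides the enclosed mass, a force proportional to the local density, which is not controlled. That force is quadratic in the relative radial velocity of the stars being crossed, and successive crossings of two stars alternate in direction. Its time integral is therefore bounded by the total mass over the radius. After this step we can argue as Horst \cite{H} did in the Newtonian case. In scalar gravity, the energy moment $\int(\omega\cdot x-b)_+\rho\,dx$ would be convex in $(t,b)$ if gravitational tension were absent. We test its convexity only at points where it is touched from above by a flat parabola. The corresponding planes avoid all concentrations of energy, and across them the tension is integrable in time. Testing convexity in this way is an idea from viscosity solutions \cite{ALL}. Here it plays the role of Graf's vector field \cite{G}.

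Section \ref{results} contains the statements. Sections \ref{impulse} and \ref{global} treat the Einstein-Vlasov system. Sections \ref{limit} and \ref{properties}, which are independent of them, treat the Nordstr\"om-Vlasov system.

We close with what is not proved. In neither theory do we show that the surviving galaxies relax to steady states. In scalar gravity we do not show that the energy moving at the speed of light is carried by the field alone, rather than by a vanishing mass of very fast stars.

\section{Global existence and final state}\label{results}

Initial data for (\ref{ev1})-(\ref{ev2}) are non-zero, non-negative, spherically symmetric functions $\fin\in C^1_c(\R^6)$ with $2m<r$ for $r>0$. By \cite{RR1} they launch a unique regular solution on a maximal interval $[0,T)$, and $T=\infty$ if $|v|$ stays bounded on the support of $f$. We set
\[
\Lambda=H^2\sup_{x,v}\,\jv^5\fin(x,v).
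\]
A \emph{star} is a unit timelike geodesic issuing from a point $z=(x,v)$ of ${\rm supp}\fin$. The function $f$ is constant along stars, and the geodesic flow carries the measure $dM=e^{\lambda(0)}\fin dz$ into $e^{\lambda(t)}f(t)\,dx\,dv$.

\begin{theorem}\label{T1}
There are universal constants $\varepsilon_0,C>0$ with the following property. If $\Lambda\leq\varepsilon_0$, then the solution of (\ref{ev1})-(\ref{ev2}) exists for all $t\in\R$, the spacetime is causally geodesically complete, and everywhere
\[
\frac mr+|\mu|\leq C\Lambda^{1/3},\qquad f\leq C\Lambda H^{-2}\jv^{-5}.
\]
Every star satisfies $|v(t)|\leq3|v(0)|+C\Lambda^{1/6}$. If moreover $H<M$, then
\[
m\Big(t,\frac{CH^2}{M-H}\Big)\geq\frac{M-H}C\qquad\text{for all }t.
\]
\end{theorem}

The next theorem requires no smallness.

\begin{theorem}\label{T2}
Consider any solution of (\ref{ev1})-(\ref{ev2}) which exists for all $t\geq0$. Each star either escapes, meaning that
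\[
v(t)\to v_\infty\neq0,\qquad x(t)=t\,\hat v_\infty+O(\log t),\qquad\hat v_\infty=v_\infty/\langle v_\infty\rangle,
\]
or satisfies $r(t)^{3/2}\leq r(0)^{3/2}+CH^{1/2}t$ for all $t\geq0$, with $C$ universal. Let $Z_\infty$ be the set of escaping stars and $H_0=H-\int_{Z_\infty}\langle v_\infty\rangle\,dM$. Then $m(t,\varrho(t))\to H_0$ whenever $\varrho(t)/t^{2/3}\to\infty$ and $\varrho(t)/t\to0$. For every bounded continuous $\chi$,
\[
\int\chi(x/t)\rho\,dx\to H_0\,\chi(0)+\int_{Z_\infty}\chi(\hat v_\infty)\langle v_\infty\rangle\,dM.
\]
\end{theorem}

Some comments are in order.
\begin{itemize}
\item[i)] The number $\Lambda$ is invariant under the scaling $f\mapsto a^2f(at,ax,v)$ of the system, and the size of the support does not enter. Restoring the speed of light $c$ for a Newtonian datum $g\in C^1_c$ amounts to taking $\fin=c^{-3}g(x/c^2,cv)$. Then $\Lambda=O(c^{-3})$, and $c^2(H-M)$ tends to the Newtonian energy of $g$. So Theorem \ref{T1} applies to every spherical $g\geq0$ for large $c$. If $g$ has negative energy, the solution never disperses.
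\item[ii)] Some bound on $\Lambda$ is necessary, by \cite{AKR2}. For fermions with at most mildly relativistic momenta the exclusion principle bounds $\Lambda/H^2$. Theorem \ref{T1} then rules out collapse below a fixed multiple of the Chandrasekhar mass.
\item[iii)] The proof works with any exponent $k>4$ in place of $5$. For $k<4$ the bound on $m/r$ fails, as the data $P^{-4}g(x,v/P)$ with $P\to\infty$ show.
\end{itemize}

We turn to (\ref{nv1})-(\ref{nv2}), with data $(f,\phi,\phi_t)_{|t=0}=(\fin,\phi_0,\phi_1)$ such that
\begin{equation}\label{data}
\begin{gathered}
0\leq\fin\in C^1_c,\qquad\phi_0\in C^3,\qquad\phi_1\in C^2,\\
\langle x\rangle|\phi_0|+\langle x\rangle^2\big(|\nabla\phi_0|+|\phi_1|\big)\leq C.
\end{gathered}
\end{equation}
This class allows the $1/|x|$ tail of a steady state. By \cite{C} and finite speed of propagation, there is a unique global solution $(f,\phi)\in C^1\times C^2$, and $f(t)$ has compact support. We write $\gamma(y)=(1-|y|^2)^{-1/2}$, with $\gamma^{-1}=0$ for $|y|=1$.

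\begin{theorem}\label{T3}
For all data (\ref{data}) there is a positive measure $\nu$ on $\{|y|\leq1\}$ such that, for every bounded continuous $\chi$, as $t\to\infty$,
\begin{equation}\label{conv}
\int\chi(x/t)\rho\,dx\to\int\chi\,d\nu,\qquad\int\chi(x/t)q\,dx\to\int\chi(y)\,y\,d\nu.
\end{equation}
Let $v_1,v_2,\dots$ be the atoms of $\nu$ in the open ball, if there are any, and write
\[
\nu=\sum_j\gamma(v_j)H_j\,\delta_{v_j}+\nu_{\rm free}+\nu_{\rm rad},\qquad\BB=M-\int\gamma^{-1}d\nu,
\]
where $\nu_{\rm free}$ is atomless on the open ball and $\nu_{\rm rad}$ lives on the sphere. There are $r(t)=o(t)$ and integers $N(t)$, tending to the number of the $v_j$, such that for large $t$ the sets
\[
\mathcal G_j=\{|x-tv_j|<r(t)\}\quad(j\leq N(t)),\qquad\mathcal W=\{|x|>t-r(t)\}
\]
are disjoint and the following holds, $\mathcal F$ being the complement of their union.
\begin{itemize}
\item[(i)] Galaxies: $\int_{\mathcal G_j}(\rho,q)\,dx\to\gamma(v_j)H_j\,(1,v_j)$. The rest masses $M_j(t)=\int_{\mathcal G_j}n\,dx$ satisfy $\liminf M_j(t)\geq H_j$ and $\sum_{j\leq N(t)}(M_j(t)-H_j)\to\BB$.
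\item[(ii)] Free stars: $\int_{\mathcal F}\chi(x/t)n\,dx\to\int\chi\gamma^{-1}d\nu_{\rm free}$, and
\[
\int_{\mathcal F}\Big(\phi_t^2+|\nabla\phi|^2+n|\phi|+\int\big|p-\langle p\rangle x/t\big|f\,dp\Big)dx\to0.
\]
\item[(iii)] Radiation: $\int_{\mathcal W}n\,dx\to0$ and $\int_{\mathcal W}\chi(x/t)\rho\,dx\to\int\chi\,d\nu_{\rm rad}$.
\end{itemize}
\end{theorem}

By (i), $\BB$ is the total binding energy of the galaxies. It decides whether the concentration function $\CC(t)=\sup_{z\in\R^3}\int_{|x-z|\leq1}n(t,x)\,dx$ decays.

\begin{theorem}\label{T4}
One has $\BB\geq0$ and $\BB\geq M-\sqrt{H^2-|Q|^2}$. If $\BB>0$, then $\liminf_{t\to\infty}\CC(t)>0$. If $\BB=0$, then $T^{-1}\int_0^T\CC(t)\,dt\to0$.
\end{theorem}

\begin{corollary}\label{cor}
Let $z(t)\in\R^3$ satisfy $\sup_{|t-t'|\leq1}|z(t)-z(t')|<\infty$, and suppose that $\liminf_{t\to\infty}\int_{|x-z(t)|\leq R}n\,dx>0$ for some $R$. Then $z(t)/t$ converges to one of the $v_j$.
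\end{corollary}

These results sharpen both parts of \cite{CSS}. For compactly supported data, the lower bound on the conformal energy becomes an exact limit:
\[
t^{-2}\int|x|^2\rho\,dx\to\int|y|^2d\nu=H-\int\gamma^{-2}d\nu\geq H-M+\BB.
\]
Next, orbital stability keeps $f(t)$ close in $L^1$ to a translate $f_0(x-z(t),p)$ of a compactly supported steady state of mass $M$, and says nothing about $z(t)$. If the distance is at most $M/4$, a ball of fixed radius about $z(t)$ holds at least $3M/4$ of the mass. Two such balls at the same time must meet and stars are slower than light, so Corollary \ref{cor} applies. Hence the perturbed galaxy has an asymptotic velocity.

\section{Bounds on the gravitational impulse}\label{impulse}

In this section and the next, $C$ and $c$ denote universal positive constants. We fix a solution of (\ref{ev1})-(\ref{ev2}) on $[0,T)$. Note that $\mu\leq0\leq\lambda$ and $\varpi\leq\rho$. We say that the field is \emph{weak} at a point if $e^\lambda\leq2$ and $e^\mu\geq1/2$ there. By (\ref{ev2}), the field is weak for $r\geq10H$, and there $\lambda+|\mu|\leq CH/r$.

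Consider a future directed causal geodesic of mass $m_0\in\{0,1\}$. A prime denotes the derivative in the affine parameter $s$, and a dot the derivative in $t$. The momentum $v$ has radial part $w=e^\lambda r'$ and the same tangential part as $x'$. The vector $x\times x'$ is constant. With $L=|x\times x'|^2$ and $E=(m_0^2+|v|^2)^{1/2}$, the geodesic equations give
\begin{equation}\label{geo}
t'=e^{-\mu}E,\qquad w'=-e^{-\mu}\lambda_twE-e^{-\lambda}\mu_rE^2+e^{-\lambda}L/r^3.
\end{equation}
In particular $|\dot x|\leq1$. Since $|\dot v|\leq C(t)E$ with $C(t)$ locally bounded, the geodesic is defined for all $t\in[0,T)$. We shall use
\[
E_*=(m_0^2+|x'|^2)^{1/2},\qquad\beta=w/E,\qquad\beta_*=r'/E_*,
\]
so that $E_*\leq E\leq e^\lambda E_*$. Quantities which belong to the surrounding stars carry a tilde. Along the geodesic we define
\[
\Theta=\varpi-2\beta j+\beta^2\rho=\int\tilde E\,(\tilde\beta-\beta)^2f\,d\tilde v\in[0,4\rho],\qquad G=\frac m{r^2}+4\pi r\,\Theta.
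\]

\begin{lemma}\label{force}
Every causal geodesic satisfies
\[
x''=-\Big[\frac m{r^2}\Big(m_0^2+\frac{3L}{r^2}\Big)+4\pi rE^2\Theta\Big]\frac xr.
\]
Consequently $|dx'/dt|\leq6E_*G$ wherever the field is weak.
\end{lemma}
\begin{pf}
We differentiate $r'=e^{-\lambda}w$ and use (\ref{geo}):
\[
r''=-2e^{-\lambda-\mu}\lambda_twE-e^{-2\lambda}(\mu_rE^2+\lambda_rw^2)+e^{-2\lambda}L/r^3.
\]
Insert $\lambda_r=e^{2\lambda}(4\pi r\rho-m/r^2)$ and the equations for $\lambda_t$ and $\mu_r$. This gives
\[
r''=-4\pi r(\varpi E^2-2jwE+\rho w^2)-\frac m{r^2}(E^2-w^2)+\Big(1-\frac{2m}r\Big)\frac L{r^3}.
\]
Now $E^2-w^2=m_0^2+L/r^2$, and $x''=(r''-L/r^3)x/r$ because $x\times x'$ is constant. The formula follows, and extends by continuity to $r=0$. The bracket is at most $3E^2G$, and $ds/dt\leq1/E$.
\end{pf}

The next estimate says that, on average over a light crossing time, $G$ is no larger than the Newtonian force of the total mass. It assumes no bound on $f$, on the momenta, or on the interior of the solution.

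\begin{proposition}\label{window}
There is a universal $A\geq20$ such that, for every causal geodesic and every $t_0$ with $r(t_0)\geq AH$,
\[
\int_{t_0}^{\min(t_0+r(t_0)/16,\,T)}G\,dt\leq\frac{CH}{r(t_0)}.
\]
\end{proposition}
\begin{pf}
Let $R=AH/2$. The constants below do not depend on $A\geq20$. If $d=r(t_0)-R>0$, we call $[t_0,t_0+d/8]$ a \emph{window} of the geodesic. For $T_1<T$ let $I(T_1)$ be the supremum, over all causal geodesics and all their windows, of the integral of $G$ over the part of the window in $[0,T_1]$. On compact time intervals $G$ is bounded independently of the geodesic. Hence $I$ is continuous and $I(0)=0$.

Assume $I(T_1)\leq1$. Fix a geodesic and a window, and let $W$ be the part of the window in $[0,T_1]$. On $W$ we have $|r-r(t_0)|\leq d/8$. Let $Z$ be the set of stars whose radius $\tilde r$ satisfies $|\tilde r-r|\leq d/4$ at some time in $W$. Such a star has $\tilde r-R\geq d/2$ throughout $W$. So $W$ is covered by two of its windows, and $\int_W\tilde G\,dt\leq2$. Both geodesics stay in the weak field region during $W$.

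By Lemma \ref{force}, $|d\log E_*/dt|+|d(x'/E_*)/dt|\leq CG$. Also $|d(x/r)/dt|\leq1/r\leq2/d$. The same bounds hold for the stars in $Z$. Since $\beta_*=(x/r)\cdot(x'/E_*)$, the function $\zeta=\tilde E_*(\tilde\beta_*-\beta_*)$ satisfies
\[
\sup_W|\zeta|+\int_W|\dot\zeta|\,dt\leq C\tilde E_*(t_0).
\]
Let $h_\epsilon$ increase smoothly from $0$ to $1$ on $[-\epsilon,\epsilon]$, with $\epsilon<d/4$, and be constant elsewhere. An integration by parts gives, for each star in $Z$,
\[
\int_W\frac{d}{dt}\big[h_\epsilon(\tilde r-r)\big]\,\zeta\,dt\leq C\tilde E_*(t_0).
\]
For the other stars the derivative on the left vanishes. We integrate over $Z$ with respect to $dM$. The right hand side gives at most $C\int_{|x|\geq R}e^\lambda\rho(t_0)\,dx\leq CH$. On the left we pass, at each time, to the measure $e^\lambda f\,d\tilde x\,d\tilde v$, and let $\epsilon\to0$. Since $\dot r=e^{\mu-\lambda}\beta$, we obtain
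\begin{equation}\label{cross}
\int_W4\pi r^2e^{\mu}\int\tilde E_*(\tilde\beta-\beta)(\tilde\beta_*-\beta_*)f\,d\tilde v\,dt\leq CH,
\end{equation}
where all quantities are evaluated at the radius $r(t)$.

At a given point, $E_*^2=E^2-(1-e^{-2\lambda})w^2$. Hence $\beta_*=\Phi(\beta)$ and $\tilde\beta_*=\Phi(\tilde\beta)$ with the same function
\[
\Phi(\beta)=\frac{e^{-\lambda}\beta}{\sqrt{1-(1-e^{-2\lambda})\beta^2}},\qquad\frac{d\Phi}{d\beta}\geq e^{-\lambda}.
\]
So the inner integral in (\ref{cross}) is at least $\Theta/4$, and $\int_Wr^2\Theta\,dt\leq CH$. Adding the term $m/r^2\leq H/r^2$, we find
\[
\int_WG\,dt\leq\frac{C_0H}{r(t_0)}\leq\frac{2C_0}A
\]
with a universal $C_0$. Choose $A\geq4C_0$. Then $I(T_1)\leq1$ implies $I(T_1)\leq1/2$. By continuity the assumption, and with it the last estimate, holds for all $T_1<T$. Finally $d\geq r(t_0)/2$ if $r(t_0)\geq AH$.
\end{pf}

Suppose now that $\rho\leq K$ everywhere, and put $\eta=(KH^2)^{1/3}$ and $R_K=H/\eta$, so that $KR_K^2=\eta$. We use $m\leq\frac{4\pi}3Kr^3$ for $r\leq R_K$ and $m\leq H$ for $r\geq R_K$. If $\eta$ is below a universal constant, (\ref{ev2}) gives
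\begin{equation}\label{metric}
\frac mr+\lambda+|\mu|\leq C\eta,
\end{equation}
and the field is weak everywhere. The next lemma shows that a particle well above the escape speed is hardly deflected.

\begin{lemma}\label{deflect}
There is a universal $c_0>0$ with the following property. Take a causal geodesic and a time $t_0$, and let $b=|x'(t_0)|/E_*(t_0)$. Assume that either
\begin{itemize}
\item[(a)] $x\cdot x'\geq0$ at $t_0$ and $H\leq c_0b^2r(t_0)$, or
\item[(b)] $\rho\leq K$ on $[0,T)\times\R^3$ and $\eta\leq c_0b^2$.
\end{itemize}
Then
\begin{equation}\label{straight}
|x'(t)-x'(t_0)|\leq\tfrac12|x'(t_0)|\qquad\text{for }t_0\leq t<T.
\end{equation}
In case (a) we have moreover
\[
r(t)\geq\tfrac12r(t_0)+cb(t-t_0),\qquad\int_t^TG\,dt'\leq\frac{CH}{b\,\inf_{t'\geq t}r(t')}.
\]
\end{lemma}
\begin{pf}
We work on the maximal interval starting at $t_0$ on which (\ref{straight}) holds. Let $\omega=x'(t_0)/|x'(t_0)|$. The velocity, and hence the displacement $x(t)-x(t_0)$, makes an angle of at most $\pi/6$ with $\omega$. In case (a) the angle between the displacement and $x(t_0)$ is then at most $2\pi/3$, so
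\[
r(t)\geq\tfrac12\big(r(t_0)+|x(t)-x(t_0)|\big).
\]
Put $R=r(t_0)/2$ in case (a) and $R=R_K$ in case (b). In both cases $H/R\leq2c_0b^2$. For small $c_0$ it follows that $R\geq AH$ and that the field is weak along the path. Since $E_*\leq\frac32E_*(t_0)$, we get $\omega\cdot\dot x\geq b/12$.

Thus, for $k\geq0$, the times at which $2^kR\leq r\leq2^{k+1}R$ lie in an interval of length $C2^kR/b$. They can be covered by $C/b$ intervals of length $2^kR/16$, each starting at such a time. By Proposition \ref{window} they contribute at most $CH/(2^kRb)$ to $\int G\,dt$. Times with $r<R$ occur only in case (b). They have measure at most $CR/b$, and $G\leq CKR$ there, so they contribute at most $CKR^2/b=CH/(Rb)$. Summing and using Lemma \ref{force},
\[
|x'(t)-x'(t_0)|\leq\frac{CH}{Rb}\,E_*(t_0)\leq Cc_0\,|x'(t_0)|.
\]
For small $c_0$ this improves (\ref{straight}), which therefore holds up to $T$. The bound on $\int_t^TG$ follows by summing only over the shells visited after time $t$.
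\end{pf}

\section{Global existence and escape of stars}\label{global}

\begin{pf}[Proof of Theorem \ref{T1}]
Since $\int\jv^{-4}dv=\pi^2$, we have $\rho(0)\leq\pi^2\Lambda H^{-2}$. Put $K=2\cdot4^5\pi^2\Lambda H^{-2}$, so that $\eta=C\Lambda^{1/3}$. Choose $\varepsilon_0$ so small that $b_0=(\eta/c_0)^{1/2}\leq1/2$. Let $[0,T)$ be the maximal interval on which the solution exists and $\rho\leq K$.

Consider any unit timelike geodesic. If $|x'|\geq2b_0$ at some time, then $b\geq b_0$ at that time and Lemma \ref{deflect}(b) applies. We use it at the first such time. This gives $|x'(t)|\leq\frac32\max(|x'(0)|,2b_0)$ on $[0,T)$, a bound which is trivial if there is no such time. As $|x'|\leq|v|\leq2|x'|$,
\begin{equation}\label{vbound}
|v(t)|\leq3\max\big(|v(0)|,2b_0\big),\qquad\langle v(t)\rangle\leq4\langle v(0)\rangle.
\end{equation}
Since $f$ is constant along stars, $f\leq4^5\Lambda H^{-2}\jv^{-5}$ and $\rho\leq K/2$ on $[0,T)$. The momentum support is bounded by (\ref{vbound}). If $T$ were finite, the solution would extend beyond $T$ by \cite{RR1}, and $\rho\leq K$ would persist by continuity. Hence $T=\infty$. The stated bounds are (\ref{metric}), (\ref{vbound}) and the bound on $f$ just obtained.

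The energy $E$ is bounded along every timelike geodesic by (\ref{vbound}). It is bounded along every null geodesic by Lemma \ref{deflect}(b) with $b=1$. So $dt/ds=e^{-\mu}E$ is bounded, and $s\to\infty$ as $t\to\infty$. The hypothesis is invariant under time reversal, which settles $t<0$.

Finally, for all $t$ and $R>0$,
\[
M-H=\iint(e^\lambda-\jv)f\,dv\,dx\leq C\int\frac mr\,\rho\,dx\leq C\Big(m(t,R)+\frac{H^2}R\Big).
\]
If $H<M$, take $R=2CH^2/(M-H)$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{T2}]
Suppose that a star does not satisfy condition (a) of Lemma \ref{deflect} at any time in $[0,t]$. Whenever $\dot r>0$ we then have $\dot r\leq|x'|/E_*\leq(H/(c_0r))^{1/2}$. Therefore
\begin{equation}\label{para}
r(t)^{3/2}\leq r(0)^{3/2}+CH^{1/2}t.
\end{equation}
Suppose instead that (a) holds at some time $t_0$. Then $r$ grows linearly and $\int_t^\infty G=O(1/t)$. By Lemma \ref{force} and (\ref{straight}), $x'(t)=v_\infty+O(1/t)$ with $|v_\infty|\geq\frac12|x'(t_0)|>0$. Since $\lambda+|\mu|=O(1/t)$ along the star, $v\to v_\infty$ and $\dot x=\hat v_\infty+O(1/t)$. So the star escapes. Moreover $E(t)\leq C\langle v_\infty\rangle$ for all $t\geq t_0$, again by (\ref{straight}).

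For bounded continuous $\chi$ we have
\[
\int_{|x|>\varrho(t)}\chi(x/t)\rho\,dx=\int1_{\{r(t)>\varrho(t)\}}\,\chi\big(x(t)/t\big)\,e^{-\lambda}E(t)\,dM.
\]
The integrand tends to $\chi(\hat v_\infty)\langle v_\infty\rangle$ on $Z_\infty$ and to zero elsewhere. Fatou's lemma with $\chi=1$ shows that $\langle v_\infty\rangle$ is integrable on $Z_\infty$. For large $t$, every star with $r(t)>\varrho(t)$ violates (\ref{para}), so it has satisfied (a) by time $t$. Hence the integrand is dominated by $C\langle v_\infty\rangle1_{Z_\infty}$, and we may pass to the limit. The choice $\chi=1$ gives $m(t,\varrho(t))\to H_0$. On $|x|\leq\varrho(t)$ we have $x/t\to0$ uniformly, which gives the last claim.
\end{pf}

\section{Existence of a limit distribution}\label{limit}

From now on $(f,\phi)$ solves (\ref{nv1})-(\ref{nv2}), and $C$ may depend on $\fin$ and on the constant in (\ref{data}). The support of $f(t)$ lies in $|x|\leq R_0+t$ for some $R_0$. We shall use $|q|\leq\rho$, $|\tau|\leq C\rho$, $S\leq e^\phi n\leq\rho$ and the identity
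\begin{equation}\label{lagr}
4\LL=\Box(\phi^2)+2S\phi.
\end{equation}

\begin{lemma}\label{basic}
For $R\geq1$, $T\geq1$ and $0\leq t\leq T$,
\[
\phi\leq C,\qquad\|\phi(t)\|_6\leq C,\qquad\int_{|x|>t+R}\rho\,dx\leq\frac CR,\qquad\|\phi(t)\|_{L^2(|x|\leq5T)}\leq CT^{4/5}.
\]
\end{lemma}
\begin{pf}
Let $\phi_{\rm hom}$ be the free wave with data $(\phi_0,\phi_1)$. Kirchhoff's formula bounds $|\phi_{\rm hom}(t,x)|$ by the mean of $|\phi_0|+t|\nabla\phi_0|+t|\phi_1|$ over the sphere of radius $t$ about $x$. The mean of $1/|x|$ over such a sphere is at most $1/t$, so $\phi_{\rm hom}$ is bounded. As $S\geq0$, we have $\phi\leq\phi_{\rm hom}$, with equality for $|x|>R_0+t$. In particular $\phi(t)$ vanishes at infinity, and the second bound is Sobolev's inequality. The third follows from (\ref{cons}), $|q|\leq\rho$ and (\ref{data}).

Integrating Kirchhoff's bound gives $\|\phi_{\rm hom}(t)\|_{L^1(|x|\leq5T)}\leq CT^2$. Also
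\[
\|\phi(t)-\phi_{\rm hom}(t)\|_1=\int_0^t(t-t')\int S(t',x)\,dx\,dt'\leq Ht^2.
\]
The last bound follows from $\|\phi\|_2\leq\|\phi\|_1^{2/5}\|\phi\|_6^{3/5}$ on the ball.
\end{pf}

The potential energy of a region is superlinear in its energy.

\begin{lemma}\label{local}
Let $D\subset D'\subset\R^3$ and let $\zeta$ be Lipschitz with $1_D\leq\zeta\leq1_{D'}$. Put $h=\int_{D'}\rho\,dx+\|\phi\nabla\zeta\|_2^2$. Then $\int_Dn\,dx\leq Ch$ and $\int_Dn|\phi|\,dx\leq Ch^{4/3}$.
\end{lemma}
\begin{pf}
Splitting the integral for $n$ at $|p|=P$ gives $n\leq CP^3+\rho/P$, whence $n^{4/3}\leq C\rho$. With $M_D=\int_Dn$, H\"older's inequality yields
\begin{equation}\label{holder}
\|n\|_{L^{6/5}(D)}\leq CM_D^{1/3}\Big(\int_D\rho\,dx\Big)^{1/2}.
\end{equation}
By Sobolev's inequality $\|\zeta\phi\|_6\leq Ch^{1/2}$. Hence $\int_Dn|\phi|\leq CM_D^{1/3}h$. Since $1\leq e^\phi+|\phi|\leq E+|\phi|$, we get $M_D\leq h+CM^{1/3}h$. Both claims follow.
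\end{pf}

\begin{lemma}\label{touch}
Let $F(t,b)$ be continuous on $[0,T]\times\R$, twice differentiable in $t$, and of at most linear growth in $b$. For $\epsilon>0$ put
\[
F^\epsilon(t)=\max_b\Big[F(t,b)-\frac{b^2}{2\epsilon}\Big].
\]
Suppose that $\partial_t^2F(t,b)\geq-\kappa$, with $\kappa>0$, whenever $0<t<T$ and the maximum is attained at $b$. Then
\[
F^\epsilon(t)\leq\Big(1-\frac tT\Big)F^\epsilon(0)+\frac tT\,F^\epsilon(T)+\kappa T^2.
\]
\end{lemma}
\begin{pf}
Let $\ell$ be the affine function equal to $F^\epsilon$ at $0$ and $T$. Suppose that $F^\epsilon(t)-\ell(t)-\kappa t(T-t)$ had a positive maximum, at $t_1$ say. Let $b$ realize $F^\epsilon(t_1)$. Then $F(t,b)-\ell(t)-\kappa t(T-t)$ has an interior maximum at $t_1$ too. So $\partial_t^2F(t_1,b)\leq-2\kappa$, a contradiction.
\end{pf}

\begin{proposition}\label{exist}
The first limit in (\ref{conv}) exists, for a measure $\nu$ of mass $H$ on the closed unit ball.
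\end{proposition}
\begin{pf}
Fix a unit vector $\omega$ and $a\in[-1,1]$, and let
\[
\Gamma(t)=\int_{|x|\leq2t}(\omega\cdot x/t-a)_+\,\rho\,dx.
\]
We claim that, for large $T$,
\begin{equation}\label{mono}
\Gamma(t)\leq\Gamma(T)+CT^{-0.01}\qquad(T/2\leq t\leq T).
\end{equation}
Chaining this over dyadic intervals gives $\Gamma(t)\leq\Gamma(t')+Ct^{-0.01}$ for all $t'\geq t$. So the bounded function $\Gamma$ converges. By Lemma \ref{basic}, the measures $\chi\mapsto\int\chi(x/t)\rho\,dx$ are tight, and their limit points have mass $H$ and live on the closed unit ball. All limit points give the same value to $\int(\omega\cdot y-a)_+$. Hence they have the same one-dimensional marginals, and they coincide.

To prove (\ref{mono}), take $T\geq R_0$. Multiply $(\phi_0,\phi_1)$ by a smooth function of $x/T$ which equals $1$ for $|x|\leq3T$ and $0$ for $|x|\geq4T$. The new data satisfy (\ref{data}) uniformly in $T$. On $[0,T]$ this changes neither $f$ nor the field in $|x|\leq2T$, so we may work with the new solution. It is supported in $|x|\leq5T$, and $\|\phi(t)\|_2\leq CT^{4/5}$. Set
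\[
\sigma=T^{0.93},\qquad\epsilon=T^{0.99},\qquad\alpha=T^{4/5}/\sigma=T^{-0.13}.
\]
Let $\vartheta\geq0$ be smooth and even, supported in $[-1,1]$, with integral one. Let $\Psi$ be the convolution of $\vartheta$ with $s\mapsto s_+$, so that $\Psi''=\vartheta$. With $s=(\omega\cdot x-at-b)/\sigma$ define
\[
F_0(t,b)=\sigma\int\Psi(s)\rho\,dx,\qquad F(t,b)=F_0(t,b)-\frac{1-a^2}{4\sigma}\int\vartheta(s)\phi^2dx.
\]
Then $|F-F_0|\leq C\sigma\alpha^2$. By (\ref{cons}),
\begin{align*}
\partial_t^2F_0&=\frac1\sigma\int\vartheta(s)\big[\omega\cdot\tau\omega-2a\,\omega\cdot q+a^2\rho\big]dx\\
&=\frac1\sigma\int\vartheta(s)\Big[\int(\omega\cdot p-aE)^2f\,\frac{dp}E+(\omega\cdot\nabla\phi+a\phi_t)^2+(1-a^2)\LL\Big]dx.
\end{align*}
Only the last term can be negative. We rewrite it by means of (\ref{lagr}) and
\[
\int\vartheta(s)\Box(\phi^2)\,dx=\frac{d^2}{dt^2}\int\vartheta(s)\phi^2dx+\frac{4a}\sigma\int\vartheta'(s)\phi\phi_t\,dx-\frac{1+a^2}{\sigma^2}\int\vartheta''(s)\phi^2dx.
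\]
The last two terms are $O(\alpha)$, and the first is cancelled by the correction in $F$. As $S\leq Cn$, we obtain
\begin{equation}\label{Ftt}
\partial_t^2F\geq-\frac C\sigma\Big(\alpha+\int_{|s|\leq1}n|\phi|\,dx\Big).
\end{equation}

Now let $b$ realize $F^\epsilon(t)$. Comparison with $b\pm4\sigma$ gives
\[
F(t,b+4\sigma)+F(t,b-4\sigma)-2F(t,b)\leq16\sigma^2/\epsilon.
\]
The function $\Psi(s+4)+\Psi(s-4)-2\Psi(s)$ is the convolution of $\vartheta$ with $(4-|s|)_+$. It is non-negative, and at least $1$ for $|s|\leq2$. Therefore
\[
\int_{|s|\leq2}\rho\,dx\leq C(\sigma/\epsilon+\alpha^2)\leq CT^{-0.06}.
\]
Apply Lemma \ref{local} to the slabs $|s|\leq1$ and $|s|\leq2$, with $\|\phi\nabla\zeta\|_2\leq C\alpha$. It gives $\int_{|s|\leq1}n|\phi|\leq CT^{-0.08}$. So $\partial_t^2F(t,b)\geq-CT^{-1.01}$ by (\ref{Ftt}), and Lemma \ref{touch} applies with $\kappa T^2=CT^{0.99}$.

Let $g(t)=\int(\omega\cdot x-at)_+\rho\,dx$. Since $|\partial_bF_0|\leq C$ and $|F_0(t,0)-g(t)|\leq C\sigma$, we have $|F^\epsilon-g|\leq C\epsilon$. By (\ref{data}), $g(0)\leq C\log T$. Hence
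\[
g(t)\leq\frac tT\,g(T)+CT^{0.99}.
\]
Finally $|g(t)-t\Gamma(t)|\leq C$ for $T/2\leq t\leq T$, because the energy in $2t<|x|\leq5T$ is at most $C/t$. This proves (\ref{mono}).
\end{pf}

\section{Properties of the limit distribution}\label{properties}

We write $y=x/t$. To a density $u(t,x)$ we associate the measures
\[
u^t(\chi)=\int\chi(x/t)\,u(t,x)\,dx,\qquad\bar u^T=\frac1T\int_1^Tu^t\,dt.
\]
Fix a sequence $T_i\to\infty$. After extracting a subsequence, $u^{T_i}$ and $\bar u^{T_i}$ converge against continuous compactly supported functions, for all the densities used below. We call the limits $u^\infty$ and $\bar u$. Thus $\rho^\infty=\bar\rho=\nu$. Since the sequence is arbitrary, what we prove for all such limits holds as $t\to\infty$. Let $\AAA$ be the countable set of all atoms of $\nu$, including any on the sphere.

\begin{lemma}\label{atomic}
The limits of $n$ and of $n|\phi|$ are bounded by $C\nu$. The limits of $n|\phi|$ are concentrated on $\AAA$, and so is $\bar\LL=\frac12\overline{S\phi}$.
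\end{lemma}
\begin{pf}
Apply Lemma \ref{local} to the sets $y\in B_r(z)$ and $y\in B_{2r}(z)$, for $|z|\leq2$ and $r\leq1$. By Lemma \ref{basic}, $\|\phi\nabla\zeta\|_2\leq Ct^{-1/5}/r\to0$. Hence the limits of $n$ and of $n|\phi|$ give to $B_r(z)$ a mass of at most $C\nu(\bar B_{2r}(z))$ and $C\nu(\bar B_{2r}(z))^{4/3}$ respectively. Cover a compact set by such balls, centered in it, whose doubles have bounded overlap, and let $r\to0$. This gives the bounds by $C\nu$. If the compact set misses $\AAA$, then $\sup_z\nu(\bar B_{2r}(z))\to0$ on it, so the limits of $n|\phi|$ vanish on it.

Finally test (\ref{lagr}) with $\chi(x/t)$ on $1\leq t\leq T$ and integrate by parts. By Lemma \ref{basic} the term $\Box(\phi^2)$ contributes $O(T^{4/5})$. Hence $\bar\LL=\frac12\overline{S\phi}$, and $|S\phi|\leq Cn|\phi|$.
\end{pf}

For bounded $y$, all our densities are bounded by $C(\rho+n+n|\phi|)$. Their limits are therefore bounded by $C\nu$ in absolute value.

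\begin{lemma}\label{cold}
One has $q^\infty=\bar q=y\nu$ and
\begin{equation}\label{trace}
\overline{S(1-\phi)}=(1-|y|^2)\,\nu.
\end{equation}
For $V=\int|\hat p-y|f\,dp$, the measure $\bar V$ is concentrated on $\AAA$.
\end{lemma}
\begin{pf}
Let $k=q-y\rho$ and $\Pi=\tau-y\otimes q-q\otimes y+\rho\,y\otimes y$. Explicitly,
\begin{equation}\label{Pi}
\Pi=\int(p-yE)^{\otimes2}f\,\frac{dp}E+(\nabla\phi+y\phi_t)^{\otimes2}+(I-y\otimes y)\LL.
\end{equation}
For smooth compactly supported functions $\chi$ and vector fields $\xi$, (\ref{cons}) gives
\begin{equation}\label{ode}
t\frac d{dt}\rho^t(\chi)=k^t(\nabla\chi),\qquad\frac d{dt}\big[t\,k^t(\xi)\big]=\Pi^t(\nabla\xi).
\end{equation}
As a function of $\log t$, $\rho^t(\chi)$ converges and has a bounded second derivative. Its first derivative $k^t(\nabla\chi)$ thus tends to zero. Integrating the second identity we get $\bar\Pi(\nabla^2\chi)=0$ for all $\chi$.

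Take $\chi=r^2\chi_0((y-z)/r)$, with $\nabla^2\chi_0(0)$ an arbitrary symmetric matrix, and let $r\to0$. Dominated convergence gives $\bar\Pi(\{z\})=0$ for every $z$. So $\bar\Pi$ vanishes on $\AAA$. Off $\AAA$ it is positive semidefinite, by (\ref{Pi}) and Lemma \ref{atomic}. Choosing $\chi=|y|^2$ near the unit ball, we see that its trace has zero integral. Hence $\bar\Pi=0$, and the averaged limit of $\int|p-yE|^2f\,dp/E$ vanishes off $\AAA$.

By (\ref{ode}), $k^T\to0$. So $q^\infty=\bar q=y\nu$ and $\bar\tau=y\otimes y\,\nu$. Now (\ref{trace}) follows from the identity $\rho-{\rm tr}\,\tau=S-2\LL$ and Lemma \ref{atomic}. For the last claim let $|y|\leq2$ and $\theta>0$. Distinguishing the cases $\phi\geq-1$ and $\phi<-1$, we find
\[
|\hat p-y|\leq\theta+\frac3\theta\,\frac{|p-yE|^2}E+3|\phi|.
\]
So $\bar V\leq\theta\bar n$ off $\AAA$, for every $\theta>0$.
\end{pf}

\begin{lemma}\label{mass}
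The measure $n^\infty$ does not charge the unit sphere, and
\[
n^\infty=\bar n=\gamma^{-1}\nu+\bb,
\]
where $\bb\geq0$ is concentrated on $\{v_j\}$ and has total mass $\BB$.
\end{lemma}
\begin{pf}
By (\ref{cons}), $t\frac d{dt}n^t(\chi)=(J-yn)^t(\nabla\chi)$. Averaging in time gives
\[
(\bar J-y\bar n)(\nabla\chi)=n^\infty(\chi)-\bar n(\chi).
\]
Take $\chi=r\chi_0((y-z)/r)$ and let $r\to0$. The right hand side is $O(r)$, so $\bar J-y\bar n$ has no atoms. It is concentrated on $\AAA$ because $|J-yn|\leq V$. Hence $\bar J=y\bar n$ and $n^\infty=\bar n$.

If $E\leq K$ and $|\phi|\leq\log K$, then $1-|\hat p|\geq e^{2\phi}/(2E^2)\geq1/(2K^4)$. Also $1-|\hat p|\leq1-y\cdot\hat p+(|y|-1)_+$. Therefore, for every $K>1$,
\[
n\leq2K^4\big[n-y\cdot J+(|y|-1)_+n\big]+\frac\rho K+\frac{n|\phi|}{\log K}.
\]
The averaged limit of the bracket is $(1-|y|^2)\bar n$, which vanishes on the sphere. Letting $K\to\infty$, we see that $\bar n$ does not charge the sphere.

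For $|y|<1$ put $\bb=\bar n-\gamma^{-1}\nu$, with $\gamma=\gamma(y)$, and
\begin{equation}\label{U}
U=\gamma(n-y\cdot J)-S(1-\phi)=\int\Big[\gamma(1-y\cdot\hat p)-\sqrt{1-|\hat p|^2}\;e^\phi(1-\phi)\Big]f\,dp.
\end{equation}
By (\ref{trace}), $\bar U=\gamma^{-1}\bb$. We have $\gamma(1-y\cdot\hat p)\geq\sqrt{1-|\hat p|^2}$, with equality at $\hat p=y$, and $0\leq1-e^\phi(1-\phi)\leq C|\phi|$. So $0\leq U\leq C_r(V+n|\phi|)$ for $|y|\leq r<1$. Hence $\bb\geq0$ is concentrated on the atoms. Since $\bar n$ has mass $M$, the mass of $\bb$ is $\BB$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{T3}]
The limits (\ref{conv}) follow from Proposition \ref{exist}, Lemma \ref{cold} and $|q|\leq\rho$. For $|y|<1$ consider
\[
X=\gamma(\rho-y\cdot q)-n+n|\phi|\;\geq\;\int Yf\,dp+\frac{1-|y|}2\big(\phi_t^2+|\nabla\phi|^2\big),
\]
where $Y=\gamma(E-y\cdot p)-1+|\phi|$. We have $Y\geq e^\phi-1+|\phi|\geq0$, and $Y=0$ only if $\phi=0$ and $p=\gamma y$. For $|y|\leq r<1$, $Y$ grows linearly in $|p|+|\phi|$. By compactness, $|p-\langle p\rangle y|\leq\theta+C_{r,\theta}Y$ there, for every $\theta>0$. By Lemmas \ref{cold} and \ref{mass}, on the open ball,
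\begin{equation}\label{X}
0\leq X^\infty=(n|\phi|)^\infty-\bb,\qquad0\leq\bar X=\overline{n|\phi|}-\bb.
\end{equation}
Thus $X^\infty$ is concentrated on $\{v_j\}$. Let $u$ be the integrand in the second formula of (ii). It follows that the restriction of $u^\infty$ to the open ball is concentrated on $\{v_j\}$.

It remains to choose the zones. For $l\in\mathbb N$ let $N_l$ be the smaller of $l$ and the number of the $v_j$. Choose $r_l\leq1/l$ such that the balls $B_{r_l}(v_j)$, $j\leq N_l$, and the set $\{|y|>1-r_l\}$ have disjoint closures and $\nu$-null boundaries. We also require that their union, with the centers $v_j$ and the unit sphere removed, has $\nu$-measure at most $1/l$. Put
\[
\delta_l=\frac1l+\sum_{j>N_l}\nu(\{v_j\}),\qquad\text{so that }\delta_l\to0.
\]
The measures $q^\infty$, $n^\infty$, $\bb$ and $u^\infty$ are bounded by $C\nu$, and they have the structure found above. Hence, with $N(t)=N_l$ and $r(t)=r_lt$, the assertions (i)-(iii) hold in the limit up to an error $C\delta_l$. This is uniform over all $\chi$ with supremum and Lipschitz constant at most one. As the sequence $T_i$ was arbitrary, they hold up to $2C\delta_l$ for $t\geq t_l$, say. Take $t_l$ increasing to infinity and use the $l$-th choice for $t_l\leq t<t_{l+1}$.
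\end{pf}

\begin{pf}[Proof of Theorem \ref{T4}]
Lemma \ref{mass} gives $\BB\geq0$. Since $\int y\,d\nu=Q$, Jensen's inequality gives $\int\gamma^{-1}d\nu\leq\sqrt{H^2-|Q|^2}$, which is the second bound.

Let $\BB>0$. By (\ref{X}), $\liminf\int n|\phi|\,dx\geq\BB$. Tile $\R^3$ by unit cubes $D$, so that $M_D\leq\CC(t)$. Subtracting from $\phi$ its mean on $D$, and using (\ref{holder}) and the Sobolev-Poincar\'e inequality, we get
\[
\int_Dn|\phi|\,dx\leq CM_D^{1/3}\int_D\rho\,dx+M_D\|\phi\|_{L^6(D)}.
\]
Summing over $D$ with H\"older's inequality gives $\int n|\phi|\,dx\leq C\,\CC(t)^{1/6}$. So $\liminf\CC>0$.

Let $\BB=0$. Then $\bb=0$ and $\bar U=0$. By (\ref{U}), $U\geq c_{r,\theta}\,n$ where $|y|\leq r<1$ and $|\phi|\geq\theta$, with $c_{r,\theta}>0$. As $\bar n$ does not charge the sphere, the time average of $\int_{|\phi|\geq\theta}n\,dx$ tends to zero for each $\theta>0$. By (\ref{holder}),
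\[
\int n|\phi|\,dx\leq\theta M+C\Big(\int_{|\phi|\geq\theta}n\,dx\Big)^{1/3}.
\]
Hence $\overline{n|\phi|}=0$, and (\ref{X}) yields
\begin{equation}\label{field}
\frac1T\int_1^T\int_{|x|\leq rt}\big(\phi_t^2+|\nabla\phi|^2\big)\,dx\,dt\to0\qquad\text{for every }r<1.
\end{equation}

Fix $\theta>0$, and suppose that at a large time $t$ a ball $B_1(z)$ holds rest mass at least $\theta$. By Lemma \ref{mass} there is $r<1$, depending only on $\theta$ and the solution, with $B_3(z)\subset\{|x|\leq rt\}$. During $[t,t+1]$ the ball $B_2(z)$ holds rest mass at least $\theta$. The stars with $E>K$ or $|\phi|>\log K$ have mass at most $H/K+C/\log K$, which is at most $\theta/2$ for a suitable $K=K(\theta)$. The other stars give $\int_{B_2(z)}S\,dx\geq\theta/(2K^3)$. Test (\ref{nv2}) with a translate of a fixed non-negative bump function, supported in $(t,t+1)\times B_3(z)$ and independent of $x$ on $B_2(z)$. After one integration by parts we find
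\[
\int_t^{t+1}\int_{B_3(z)}\big(\phi_t^2+|\nabla\phi|^2\big)\,dx\,dt'\geq c_\theta>0.
\]
By (\ref{field}), the times with $\CC(t)>\theta$ have density zero. Since $\CC\leq M$ and $\theta$ is arbitrary, the proof is complete.
\end{pf}

\begin{pf}[Proof of Corollary \ref{cor}]
Let $\theta>0$ be the lower limit in the hypothesis. The function $z(t)/t$ is bounded for large $t$. Each of its limit points is an atom of mass at least $\theta$ of some limit $n^\infty$. By Lemmas \ref{atomic} and \ref{mass}, it is one of the finitely many $v_j$ with $\nu(\{v_j\})\geq\theta/C$. The oscillation of $z(t)/t$ over unit time intervals tends to zero, so the set of limit points is connected. It is therefore a single point.
\end{pf}

\end{document}
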